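\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tail}{tail}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Sharp Tail Constant for Planar Poisson Matchings]
{The Sharp Tail Constant for Invariant Poisson Matchings in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the best possible tail, including its leading constant, of the typical
edge length $X$ in a translation-invariant perfect matching of two independent
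planar Poisson processes of unit intensity. The minimum over all such matchings
of $\limsup_{r\to\infty}r\sqrt{\log r}\,P[X>r]$ is $s_*/(2\sqrt\pi)$, where
$s_*\approx1.465$ is determined by an explicit ODE. This gives the sharp planar
answer to a question of Holroyd, Pemantle, Peres and Schramm. For fair
allocations the constant is smaller by a factor $\sqrt2$. The number $s_*$ is
the radius of the free boundary in an ergodic singular control problem of
Monge--Amp\`ere type.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{From Invariant Matchings to a Free Boundary Problem}

Let $\cR$ and $\cB$ be independent Poisson processes of unit intensity in
$\R^2$. An \emph{invariant matching} is a random bijection $\cM:\cR\to\cB$,
possibly using additional randomness, such that the law of $(\cR,\cB,\cM)$ is
invariant under translations. Its typical edge length $X$ is defined by
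\[
 P[X>r]:=E\,\#\{x\in\cR\cap[0,1)^2:\ |\cM(x)-x|>r\}.
\]
Holroyd, Pemantle, Peres and Schramm \cite{HPPS} asked for the best tail that
$X$ can have. In dimensions $d\ge3$ it is of the form $\exp(-cr^d)$, see
\cite{HPPS,Timar21}. In the plane, the excess of red points in a square is
comparable to its perimeter, and the tail is heavy. By
\cite[Theorems 1 and 2]{HPPS},
\begin{equation}\label{eq:known}
 E[X]=\infty\ \text{ for every }\cM,\qquad
 P[X>r]\le C/r\ \text{ for some }\cM.
\end{equation}
Bounds of this form first appeared in the work of Holroyd and Liggett
\cite{HL} on extra head schemes, which were linked to invariant transport in
\cite{HP}; see \cite{Timar09} for a construction on the lattice without
additional randomness. They fix the power of $r$ and leave the finer behavior
open. We determine that behavior, together with the leading constant.

Let $W$ be the positive solution of
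\begin{equation}\label{eq:ode}
 W(s)W'(s)=s\,\bigl(1-sW(s)\bigr)^2,\qquad W(0)=0,
\end{equation}
and let $s_*$ be the first point at which $sW(s)=1$
(see Lemma~\ref{lem:profile}).

\begin{theorem}\label{thm:matching}
One has
\begin{equation}\label{eq:main}
 \min_{\cM}\ \limsup_{r\to\infty}\ r\sqrt{\log r}\;P[X>r]
 =\frac{s_*}{2\sqrt\pi},
\end{equation}
where $\cM$ ranges over all invariant matchings. The minimum is attained by a
matching whose law is invariant under all isometries. Moreover, every invariant
matching satisfies
\begin{equation}\label{eq:main-average}
 \liminf_{R\to\infty}\frac1{\log\log R}
 \int_\e^R\frac{P[X>r]}{\sqrt{\log r}}\,dr\ge\frac{s_*}{2\sqrt\pi}.
\end{equation}
\end{theorem}

An \emph{invariant allocation} is a random map from $\R^2$ to $\cR$, defined
almost everywhere and jointly stationary with $\cR$, under which each point of
$\cR$ receives unit area. In this case $X$ is the distance from the origin to
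its image.

\begin{theorem}\label{thm:allocation}
For invariant allocations, \eqref{eq:main} and \eqref{eq:main-average} hold
with the constant $s_*/(2\sqrt{2\pi})$. The minimum is attained by an
allocation that is a translation-equivariant function of $\cR$.
\end{theorem}

Numerical integration, which plays no role in the proofs, gives
$s_*\approx1.465$, so the two constants are about $0.413$ and $0.292$. For a
minimizer, \eqref{eq:main-average} forces $r\sqrt{\log r}\,P[X>r]$ to converge
outside a set of zero density in the variable $\log\log r$. It also follows
that the cost $r/(\log r)^\alpha$ can have finite mean exactly when
$\alpha>1/2$; Huesmann and Sturm \cite[Theorem 1.3]{HS} proved finiteness for
$\alpha>1$. Like the planar matching in \cite{HPPS}, our optimal matching uses
additional randomness, and we do not address whether this can be avoided.

The constant differs from the one suggested by finite volume. In a box of side
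$r$, the least mean edge length is of order $\sqrt{\log r}$ \cite{AKT}. On the
torus, Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT} showed that it is
asymptotic to $\kappa_1\sqrt{(\log r)/\pi}$ with $\kappa_1\approx0.852$; see
\cite{HWWM} for the square. Equating this with $E[X\wedge r]$ and
differentiating would give \eqref{eq:main} with $\kappa_1$ in place of $s_*$.
The larger value reflects the fact that one matching has to serve all scales
at once.

\subsection{Sharing the flux among edge lengths}

We first explain formally where \eqref{eq:ode} comes from. As in the PDE
approach to matching \cite{CLPS,AST}, regard a matching as a flux with
divergence $\cR-\cB$. If $P[X>r]\approx c/(r\sqrt{\log r})$, the edges whose
logarithmic length lies in $[t,t+dt]$ carry a flux of mean magnitude
$c\,t^{-1/2}dt$. Such edges can reproduce a prescribed vector field provided it
varies slowly at scale $\e^t$. A density fluctuation of a given wavelength may
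therefore be charged to edges of any smaller length, and the problem is to
choose which.

Go through the scales from coarse to fine, and record at a fixed point the flux
$Z_t$ that has been generated but not yet charged. A new Fourier mode with
direction $\omega\in\mathbb S^1$ contributes along $\omega$, and a
divergence-free correction changes this to $\omega+a\,\omega^\perp$, where $a$
may depend on the coarser modes. This description of the corrections as
martingale controls, and the Monge--Amp\`ere operator obtained by optimizing
over $a$, are due to \cite{AGGT}. Here there is a second control: at each scale
we may remove part of $Z_t$ and hand it to edges of length $\e^t$. Postponing
the removal lets independent contributions cancel.

\subsection{Singular control and the Monge--Amp\`ere profile}

In the variables $Y=\sqrt{\pi/t}\,Z_t$ and $\tau=-\log t$, the dynamics is
autonomous:
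\[
 dY=\tfrac12Y\,d\tau
 +\int_{\mathbb S^1}(\omega+a\,\omega^\perp)\,\mathsf w(d\tau,d\omega)-dL.
\]
Here $\mathsf w$ is a white noise, normalized to have variance one per unit
time, and $dL$ is the removed flux. The constant $\sqrt\pi\,c$ becomes the
long-run mean $\lambda$ of $|dL|/d\tau$. Minimizing it is an ergodic singular
control problem (see \cite{Karatzas} for the one-dimensional theory), with
Bellman equation
\[
 \min\Bigl\{\tfrac12\sqrt{\det D^2u}+\tfrac12\,y\cdot\nabla u-\lambda,\
 1-|\nabla u|\Bigr\}=0.
\]
A radial solution is given by $\lambda=s_*/2$, with $u'=s_*W$ on $[0,s_*]$ and
$u'=1$ beyond. The corresponding policy reflects $Y$ on the circle of radius
$s_*$.

\subsection{From the control problem back to matchings}

The proofs use only discrete versions of this process and of its dual. We
realize both in the plane by iterated two-scale expansions over separated
frequency bands, a technique familiar from scale-by-scale homogenization
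\cite{CMOW}. The dual process gives a stationary test function with a
prescribed modulus of continuity, hence the lower bound. Multiscale test
functions go back to \cite{AKT}, and were applied to invariant matchings in
\cite{HMO}. The primal process gives fluxes for a bounded range of
$\log\log r$. We convert them into jumps of prescribed lengths, superpose
infinitely many ranges with increasing accuracy, and transport the remaining
error at a negligible cost.

\subsection{Notation and Organization of the Paper}

We treat both theorems together. Let $\mu$ be the counting measure of $\cR$,
and let $\nu$ be either the counting measure of $\cB$ or Lebesgue measure. Put
$\sigma=\pi^{-1/2}$ in the first case, $\sigma=(2\pi)^{-1/2}$ in the second,
and
\[
 \xi:=(\mu-\nu)/\sigma,\qquad \gamma:=\sigma s_*/2.
\]
A \emph{factor} is a measurable, translation-equivariant function of
$(\mu,\nu)$. Let $Q=[0,1)^2$. For a stationary field $F$ we write
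$E[F]=E\int_QF$ and $\|F\|_p=E[|F|^p]^{1/p}$. Jointly stationary fields that
are square integrable together with their gradients satisfy
$E[F\nabla G]=-E[G\nabla F]$ and
$\|F(\cdot+z)-F\|_2\le|z|\,\|\nabla F\|_2$.

For a random measure $\Gamma$ on $\R^2\times\R^2$, stationary under diagonal
translations, set
\[
 \tail_\Gamma(r):=E\,\Gamma(\{(x,y):x\in Q,\ |x-y|>r\}).
\]
The mass transport principle \cite[Section 2]{HPPS} states that
$E\,\Gamma(Q\times\R^2)=E\,\Gamma(\R^2\times Q)$. In particular, if two factor
couplings $\Gamma,\Gamma'$ are glued along a common marginal, their
composition has tail at $r+r'$ at most
$\tail_\Gamma(r)+\tail_{\Gamma'}(r')$.

We write $B_r$ for the open disc of radius $r$ about the origin, $v^\perp$ for
$v$ rotated by a right angle, $\nabla^\perp F=(\nabla F)^\perp$, and
$\fint d\omega$ for the average over $\mathbb S^1$. Constants implicit in
$\lesssim$ may depend on every fixed parameter, but never on the large
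parameter $T$ introduced below.

Section~\ref{sec:control} solves the control problem and builds the stationary
fluxes and test functions. Section~\ref{sec:matching} deduces
Theorems~\ref{thm:matching} and~\ref{thm:allocation}. The proofs of five
technical lemmas are given in Appendix~\ref{app}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Singular Control Problem Across Scales}\label{sec:control}

Fix a smooth nonincreasing function $S$ equal to $1$ on $[0,1/\e]$ and to $0$
on $[1,\infty)$. We denote by $S_t$ both the function
$k\mapsto S(\e^t|k|)$ and the associated Fourier multiplier, with the
convention that $\nabla$ has symbol $ik$. Given $h\in(0,1/2)$, $n\ge1$ and a
large $T$, set
\begin{equation}\label{eq:scales}
 t_j:=(1-h)^jT,\qquad r_j:=\e^{t_j},\qquad
 \delta:=\e^{-\sqrt T},\qquad \ell:=\log\frac T{t_n}=-n\log(1-h).
\end{equation}
This section proves the following primal and dual statements about the
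wavelengths between $r_n$ and $r_0$.

\begin{theorem}\label{thm:flux}
For every $\eps>0$ there are $h<\eps$, $n\ge1$ and $v_1,\dots,v_n\ge0$ with
$\sum_jv_j\le(s_*/2+\eps)nh$ such that the following holds. For all large $T$
there are factor vector fields $V_1,\dots,V_n,H$, depending measurably on $T$,
with
\begin{gather}
 (S_{t_n}-S_T)\xi=\nabla\cdot\Bigl(\sum_{j=1}^nV_j+H\Bigr),
 \label{eq:flux-div}\\
 \|V_j\|_1\le v_j\sqrt{t_j},\qquad
 \|V_j\|_8+r_j\|\nabla V_j\|_2\lesssim\sqrt T,\qquad
 \|H\|_2\lesssim\delta\sqrt T.\label{eq:flux-bounds}
\end{gather}
\end{theorem}

\begin{theorem}\label{thm:test}
Let $\eps\in(0,1/2)$, let $h$ be small enough in terms of $\eps$, and let
$n\ge1$. For all large $T$ there is a uniformly bounded factor
$\varphi:\R^2\to\R$ such that
\begin{gather}
 |\varphi(x)-\varphi(y)|\le\frac{\vartheta_T(|x-y|)}{s_*},\qquad
 \vartheta_T(r):=\int_0^{r\wedge r_0}\frac{du}{\sqrt{\max\{\log u,t_n\}}},
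 \label{eq:modulus}\\
 -E\int_Q\varphi\,d\xi\ge\Bigl(\frac12-\eps\Bigr)nh.\label{eq:reward}
\end{gather}
\end{theorem}

%-----------------------------------------
\subsection{The Monge--Amp\`ere Profile}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:profile}
There is a unique pair $s_*\in(0,\infty)$, $W\in C^1([0,s_*])$ satisfying
\eqref{eq:ode}, $0<sW(s)<1$ on $(0,s_*)$, and $s_*W(s_*)=1$. The function
$U(y):=\int_0^{|y|}W$ is smooth on $B_{s_*}$, has positive definite Hessian
there, and solves
\begin{equation}\label{eq:MA}
 \sqrt{\det D^2U}+y\cdot\nabla U=1.
\end{equation}
Its gradient is a diffeomorphism from $B_{s_*}$ onto $B_{1/s_*}$.
\end{lemma}

Let $U^*$ be the Legendre transform of $U$ on $B_{1/s_*}$. It is smooth and
$U^*\ge U^*(0)=0$. At $z=\nabla U(y)$ we have $\nabla U^*(z)=y$ and
$D^2U^*(z)=D^2U(y)^{-1}$.

For a positive definite symmetric matrix $A$ and $\omega\in\mathbb S^1$,
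\begin{equation}\label{eq:minmax}
 \min_{a\in\R}\,(\omega+a\omega^\perp)\cdot A(\omega+a\omega^\perp)
 =\frac1{\omega\cdot A^{-1}\omega}
 =\max_{\alpha\in\R}\,\bigl(2\alpha-\alpha^2\,\omega\cdot A^{-1}\omega\bigr),
\end{equation}
and diagonalizing $A$ gives
\begin{equation}\label{eq:angular}
 \fint\frac{d\omega}{\omega\cdot A^{-1}\omega}=\sqrt{\det A}.
\end{equation}
The resulting formula for the averaged minimum is the angular identity of
\cite{AGGT}. Both optimizers in \eqref{eq:minmax} are continuous in
$(A,\omega)$ and even in $\omega$.

A \emph{feedback} is a finite sum $a(y,\omega)=\sum_ma_m(y)f_m(\omega)$, where
the coefficients $a_m:\R^2\to\R$ are bounded and Lipschitz, and the
$f_m:\mathbb S^1\to\R$ are smooth and even.

\begin{lemma}\label{lem:feedback}
Let $\eps\in(0,1)$.
\begin{enumerate}
\item For every $b\in(0,s_*)$ there is a feedback $a$ such that, for
$|y|\le b$,
\begin{equation}\label{eq:primal-feedback}
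 \fint(\omega+a\omega^\perp)\cdot D^2U(y)(\omega+a\omega^\perp)\,d\omega
 +y\cdot\nabla U(y)\le1+\eps.
\end{equation}
\item There are $\rho<1/s_*$ and a feedback $\alpha$, with coefficients
vanishing outside $B_\rho$, such that, for $|z|<1/s_*$,
\begin{equation}\label{eq:dual-feedback}
 \fint\bigl(2\alpha-\alpha^2\,\omega\cdot D^2U^*(z)\omega\bigr)\,d\omega
 +z\cdot\nabla U^*(z)\ge1-\eps.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a^\star(y,\omega)$ and $\alpha^\star(z,\omega)$ be the optimizers in
\eqref{eq:minmax} for $A=D^2U(y)$, where $z=\nabla U(y)$. By \eqref{eq:MA} and
\eqref{eq:angular}, they make both left-hand sides equal to $1$. For (1),
approximate $a^\star$ uniformly on $\overline B_b\times\mathbb S^1$ by a
polynomial that is even in $\omega$, and cut off its coefficients outside
$\overline B_b$.

For (2), note that $z\cdot\nabla U^*(z)=|y|W(|y|)\to1$ as $|z|\to1/s_*$.
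Choose $\zeta\in C_c^\infty(B_{1/s_*};[0,1])$ equal to $1$ wherever
$z\cdot\nabla U^*\le1-\eps/2$. For $\alpha=\zeta\alpha^\star$, the left-hand
side of \eqref{eq:dual-feedback} is
\[
 (2\zeta-\zeta^2)\sqrt{\det A}+z\cdot\nabla U^*\ge1-\eps/2.
\]
Now replace $\alpha^\star$ by a polynomial, even in $\omega$, that is
uniformly close to it on $\operatorname{supp}\zeta\times\mathbb S^1$.
\end{proof}

%-----------------------------------------
\subsection{A Reflected Gaussian Chain}

Let $G_1,G_2,\dots$ be independent centered $\R^2$-valued Gaussian families,
indexed by the smooth even functions on $\mathbb S^1$, with
\begin{equation}\label{eq:cov}
 E\bigl[G_j[f]\otimes G_j[g]\bigr]=\fint fg\;\omega\otimes\omega\,d\omega.
\end{equation}
Let $\Pi_b$ be the nearest-point projection onto $\overline B_b$. Given a
feedback $a$, put $Y_0=0$ and, for $1\le j\le n$,
\begin{equation}\label{eq:chain}
\begin{gathered}
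 N_j:=G_j[1]+\sum_ma_m(Y_{j-1})\,G_j[f_m]^\perp,\qquad
 \widehat Y_j:=\frac{Y_{j-1}+\sqrt h\,N_j}{\sqrt{1-h}},\\
 Y_j:=\one_{j<n}\,\Pi_b\widehat Y_j,\qquad L_j:=\widehat Y_j-Y_j.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:chain}
For every $\eps>0$ one can choose $b$, $a$, $h<\eps$ and $n$ so that
$\sum_{j=1}^nE|L_j|\le(s_*/2+\eps)nh$.
\end{lemma}

\begin{proof}
Let $b<s_*$, and let $a$ satisfy \eqref{eq:primal-feedback} with accuracy
$\eps'$. Extend $W|_{[0,b]}$ to a smooth, nondecreasing, eventually constant
function $\overline W$, and set $u(y)=\int_0^{|y|}\overline W$. Then
$u\ge0=u(0)$, the third derivatives of $u$ are bounded, and
\[
 W(b)\,|y-\Pi_by|\le u(y)-u(\Pi_by).
\]
Given $Y_{j-1}=y\in\overline B_b$, the vector $N_j$ is a centered Gaussian
with covariance $\fint(\omega+a(y,\omega)\omega^\perp)^{\otimes2}d\omega$.
Taylor's formula and \eqref{eq:primal-feedback} give
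\[
 E\,u(\widehat Y_j)\le E\,u(Y_{j-1})+\tfrac h2(1+\eps')+Ch^{3/2},
 \qquad C=C(a,b).
\]
Summing these inequalities, and using
$|L_n|\le|\widehat Y_n-\Pi_b\widehat Y_n|+b$, we obtain
\[
 \sum_{j=1}^nE|L_j|\le\frac{1+\eps'+2C\sqrt h}{2W(b)}\,nh+b.
\]
Since $W(b)\to1/s_*$ as $b\uparrow s_*$, it remains to choose $b$ and $\eps'$,
then $h$, and finally $n$.
\end{proof}

%-----------------------------------------
\subsection{Band Potentials}

For $0\le t\le t'-1$ and a smooth even $f$, let $\psi_{t,t'}[f]$ be the image
of $\xi$ under the multiplier $-f(k/|k|)\,|k|^{-2}(S_t-S_{t'})(k)$. Its kernel
is a real Schwartz function, so $\psi_{t,t'}[f]$ is a smooth factor, and
$\Delta\psi_{t,t'}[1]=(S_t-S_{t'})\xi$. For $1\le j\le n$ define
\[
 \psi_j[f]:=\frac{\psi_{t_j,\,t_{j-1}-\sqrt T}[f]}{\sqrt{ht_{j-1}}},\qquad
 J:=\sum_{j=1}^n\nabla\psi_{t_{j-1}-\sqrt T,\,t_{j-1}}[1].
\]
Consecutive bands are thus separated by a gap, whose contribution is collected
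in $J$:
\begin{equation}\label{eq:linear}
 (S_{t_n}-S_T)\xi
 =\nabla\cdot\Bigl(J+\sum_{j=1}^n\sqrt{ht_{j-1}}\,\nabla\psi_j[1]\Bigr).
\end{equation}
In the next three lemmas, proved in Appendix~\ref{app}, $h$ and $n$ are fixed
and $T$ is large in terms of them.

\begin{lemma}\label{lem:bands}
For $p<\infty$, with $C=C(p,f)$,
\begin{equation}\label{eq:general-bands}
 \|\psi_{t,t'}[f]\|_p\le C\e^{t'},\quad
 \|\nabla\psi_{t,t'}[f]\|_p\le C\sqrt{t'-t},\quad
 \|\nabla^2\psi_{t,t'}[f]\|_p+\|S_t\xi\|_p\le C\e^{-t}.
\end{equation}
In particular $\|J\|_p\lesssim T^{1/4}$, $\|\nabla J\|_p\lesssim1/r_n$, and
\begin{equation}\label{eq:bands}
 \|\psi_j[f]\|_p\le C\delta r_{j-1},\qquad
 \|\nabla\psi_j[f]\|_p\le C,\qquad
 \|\nabla^2\psi_j[f]\|_p\le C/r_j.
\end{equation}
As $T\to\infty$, the family $(\nabla\psi_j[f](0))_{j,f}$ converges in
finite-dimensional distributions to $(G_j[f])_{j,f}$.
\end{lemma}

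Different bands of a Poisson process are not independent. The following
substitute requires only that the coefficient vary slowly.

\begin{lemma}\label{lem:slow}
Let $\Phi=\Phi_T$ be Lipschitz scalar factors satisfying the deterministic
bounds $|\Phi|\lesssim1$ and $|\nabla\Phi|\lesssim1/r_{j-1}$. As $T\to\infty$,
\begin{align*}
 \bigl|E[\Phi\,\nabla\psi_j[f]]\bigr|&\lesssim\delta,\\
 E\bigl[\Phi\,\nabla\psi_j[f]\otimes\nabla\psi_j[g]\bigr]
 &=E[\Phi]\fint fg\;\omega\otimes\omega\,d\omega+o(1).
\end{align*}
\end{lemma}

Since \eqref{eq:modulus} must hold everywhere, we also need a Lipschitz
truncation. We use the maximal function method of \cite{AF}. For the linear
cost on the torus, \cite{AGGT} applies a sharp truncation to the completed
test function. We truncate each band separately, which retains control at all
intermediate scales.

\begin{lemma}\label{lem:trunc}
For every $M\ge1$ there is a smooth factor $\widetilde\psi_j[f]$ such that,
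with $C=C(f)$,
\begin{gather*}
 |\widetilde\psi_j[f]|\le M\delta r_{j-1},\qquad
 |\nabla\widetilde\psi_j[f]|\le M,\qquad
 |\nabla^2\widetilde\psi_j[f]|\le CM^4/r_j,\\
 \|\nabla\widetilde\psi_j[f]-\nabla\psi_j[f]\|_2\le CM^{-3}.
\end{gather*}
\end{lemma}

%-----------------------------------------
\subsection{Stationary Fluxes and Test Functions}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
Take $b,a,h,n$ from Lemma~\ref{lem:chain} with accuracy $\eps/2$. Run the
recursion \eqref{eq:chain} at every point $x$, with $\nabla\psi_j[f](x)$ in
place of $G_j[f]$, and call the resulting factors
$\mathsf N_j,\mathsf Y_j,\mathsf L_j$. Since $|\mathsf Y_j|\le b$,
\eqref{eq:bands} gives $\|\mathsf L_j\|_p\lesssim1$ for all $p<\infty$. The
recursion is continuous in its inputs, so Lemma~\ref{lem:bands} and uniform
integrability imply
\begin{equation}\label{eq:L-limit}
 \|\mathsf L_j\|_1\longrightarrow E|L_j|\qquad(T\to\infty).
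\end{equation}
The maps $\Pi_b$ and $a_m$ are Lipschitz. Hence, with $f$ ranging over $1$ and
the $f_m$,
\[
 |\nabla\mathsf Y_j|+|\nabla\mathsf L_j|\lesssim
 \sum_f\Bigl(\bigl(1+|\nabla\psi_j[f]|\bigr)|\nabla\mathsf Y_{j-1}|
 +|\nabla^2\psi_j[f]|\Bigr).
\]
By H\"older's inequality and induction on $j$,
\begin{equation}\label{eq:Y-gradient}
 \|\nabla\mathsf Y_j\|_p+\|\nabla\mathsf L_j\|_p\lesssim1/r_j
 \qquad\text{for all }p<\infty.
\end{equation}
Define
\[
 V_j:=\sqrt{t_j}\,\mathsf L_j+\one_{j=n}J,\qquad
 H:=\sum_{j=1}^n\sqrt{ht_{j-1}}\sum_m
 \psi_j[f_m]\,\nabla^\perp\bigl(a_m(\mathsf Y_{j-1})\bigr).
\]
The recursion reads
$\sqrt{t_j}(\mathsf Y_j+\mathsf L_j)
=\sqrt{t_{j-1}}\,\mathsf Y_{j-1}+\sqrt{ht_{j-1}}\,\mathsf N_j$, and
$\mathsf Y_0=\mathsf Y_n=0$. Summing over $j$,
\[
 \sum_{j=1}^nV_j+H=J+\sum_{j=1}^n\sqrt{ht_{j-1}}
 \Bigl(\nabla\psi_j[1]
 +\nabla^\perp\sum_ma_m(\mathsf Y_{j-1})\psi_j[f_m]\Bigr).
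\]
Rotated gradients are divergence-free, so \eqref{eq:linear} gives
\eqref{eq:flux-div}. With $v_j:=E|L_j|+\eps h/2$, the bounds
\eqref{eq:flux-bounds} follow from Lemma~\ref{lem:bands},
\eqref{eq:L-limit} and \eqref{eq:Y-gradient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Take $\rho$ and $\alpha=\sum_m\alpha_mf_m$ from Lemma~\ref{lem:feedback}(2),
and put $\rho'=(\rho+1/s_*)/2$. In this proof, constants in $O(\cdot)$ depend
only on $\eps$, while $o(1)$ refers to $T\to\infty$ with $h,n$ fixed.

\textit{The dual chain.} Apply Lemma~\ref{lem:trunc} with $M=h^{-1/4}$. Put
$F_0=0$ and
\[
 \widetilde Z_j:=\sum_m\alpha_m(F_{j-1})\nabla\widetilde\psi_j[f_m],\qquad
 F_j:=\sqrt{1-h}\,\bigl(F_{j-1}+\sqrt h\,\widetilde Z_j\bigr).
\]
Also let $Z_j:=\sum_m\alpha_m(F_{j-1})\nabla\psi_j[f_m]$. Then
\begin{equation}\label{eq:Z}
 \sqrt h\,|\widetilde Z_j|=O(h^{1/4}),\qquad
 \|Z_j\|_2=O(1),\qquad\|\widetilde Z_j-Z_j\|_2=O(h^{3/4}).
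\end{equation}
Take $h$ so small that $\sqrt h\,|\widetilde Z_j|\le\rho'-\rho$ and
$\rho'<\sqrt{1-h}/s_*$. Because $\widetilde Z_j=0$ where $|F_{j-1}|\ge\rho$,
induction gives the deterministic bounds
\begin{equation}\label{eq:F}
 |F_j|\le\rho',\qquad|\nabla F_j|\lesssim1/r_j.
\end{equation}

Expand $U^*$ to second order on $\overline B_{\rho'}$. By \eqref{eq:Z}, the
remainder has mean $O(h^{5/4})$, and replacing $\widetilde Z_j$ by $Z_j$
produces an error of the same order. With the derivatives of $U^*$ evaluated
at $F_{j-1}$, we find
\[
 E[U^*(F_j)-U^*(F_{j-1})]
 =E\Bigl[\sqrt h\,Z_j\cdot\nabla U^*
 +\frac h2\bigl(Z_j\cdot D^2U^*Z_j-F_{j-1}\cdot\nabla U^*\bigr)\Bigr]
 +O(h^{5/4}).
\]
By \eqref{eq:F}, Lemma~\ref{lem:slow} applies to every Lipschitz function of
$F_{j-1}$. Thus the term linear in $Z_j$ is $o(1)$, and
\[
 E[Z_j\cdot D^2U^*Z_j]
 =E\fint\alpha(F_{j-1},\omega)^2\,\omega\cdot D^2U^*\omega\,d\omega+o(1).
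\]
Use \eqref{eq:dual-feedback}, sum over $j$, and recall that
$U^*(F_n)\ge0=U^*(F_0)$. This yields
\begin{equation}\label{eq:gain}
 h\sum_{j=1}^nE\fint\alpha(F_{j-1},\omega)\,d\omega
 \ge nh\Bigl(\frac{1-\eps}2-O(h^{1/4})\Bigr)-o(1).
\end{equation}

\textit{The modulus of continuity.} Define
\[
 \varphi_j:=\sqrt{h/t_{j-1}}\,\sum_m\alpha_m(F_{j-1})\widetilde\psi_j[f_m],
 \qquad\varphi_{\le j}:=\sum_{i=1}^j\varphi_i,\qquad
 \varphi:=\varphi_{\le n}.
\]
Lemma~\ref{lem:trunc} and \eqref{eq:F} give
$|\varphi_j|\lesssim\delta r_{j-1}$ and
\begin{equation}\label{eq:phi-j}
 \bigl|\nabla\varphi_j-\sqrt{h/t_{j-1}}\,\widetilde Z_j\bigr|\lesssim\delta.
\end{equation}
Since
$\sqrt{h/t_{j-1}}\,\widetilde Z_j=F_j/\sqrt{t_j}-F_{j-1}/\sqrt{t_{j-1}}$, we
have for $0\le j\le n$
\begin{equation}\label{eq:partial}
 \bigl|\nabla\varphi_{\le j}-F_j/\sqrt{t_j}\bigr|\lesssim\delta,\qquad
 |\varphi-\varphi_{\le j}|\lesssim\delta r_j\one_{j<n}.
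\end{equation}
Let $r=|x-y|\le r_0$. Choose the least $j\in\{1,\dots,n\}$ with $r_j\le r$, or
$j=n$ if there is none. Then $\max\{\log r,t_n\}\le t_{j-1}$. For large $T$,
with $C$ independent of $T$,
\[
 |\varphi(x)-\varphi(y)|\le r\Bigl(\frac{\rho'}{\sqrt{t_j}}+C\delta\Bigr)
 \le\frac r{s_*\sqrt{t_{j-1}}}\le\frac{\vartheta_T(r)}{s_*}.
\]
For $r>r_0$, use $|\varphi|\lesssim\delta r_0$ and
$\vartheta_T(r)\ge r_0/\sqrt T$. This proves \eqref{eq:modulus}.

\textit{The pairing with $\xi$.} Put $\psi'=\psi_{0,\,t_n-\sqrt T}[1]$ and
$\psi''=\psi_{t_n-\sqrt T,\,t_n}[1]$. By \eqref{eq:linear},
\[
 \xi=(1-S_0)\xi+\Delta\psi'+\nabla\cdot(\nabla\psi''+J)+S_T\xi
 +\sum_{j=1}^n\sqrt{ht_{j-1}}\,\Delta\psi_j[1].
\]
We claim that the first four terms contribute $o(1)$ to
$E\int_Q\varphi\,d\xi$. Note that $|\nabla\varphi|\lesssim T^{-1/2}$. By mass
transport the first contributes $E\int_Q(\varphi-S_0\varphi)\,d\xi$, and
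$|\varphi-S_0\varphi|\lesssim T^{-1/2}$. For the second, integrate by parts,
use \eqref{eq:partial}, and integrate by parts again:
\[
 |E[\varphi\Delta\psi']|\lesssim
 |E[\psi'\,\nabla\cdot F_n]|+\delta\|\nabla\psi'\|_2\lesssim\delta\sqrt T.
\]
By Lemma~\ref{lem:bands}, the third contribution is
$\lesssim T^{-1/2}T^{1/4}$ and the fourth is
$\lesssim\delta r_0\e^{-T}=\delta$. The claim follows.

In the $j$th remaining term only $\varphi_j$ matters. Indeed,
\eqref{eq:partial}, Lemma~\ref{lem:slow} and \eqref{eq:bands} give
\[
 \bigl|E[\nabla\varphi_{\le j-1}\cdot\nabla\psi_j[1]]\bigr|
 +\bigl|E[(\varphi-\varphi_{\le j})\Delta\psi_j[1]]\bigr|\lesssim\delta.
\]
Using \eqref{eq:phi-j}, \eqref{eq:Z} and Lemma~\ref{lem:slow}, we conclude
that
\begin{align*}
 -E\int_Q\varphi\,d\xi
 &=h\sum_{j=1}^nE\bigl[\widetilde Z_j\cdot\nabla\psi_j[1]\bigr]+o(1)\\
 &=h\sum_{j=1}^nE\fint\alpha(F_{j-1},\omega)\,d\omega+O(nh^{7/4})+o(1).
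\end{align*}
For small $h$ and large $T$, \eqref{eq:gain} now gives \eqref{eq:reward}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariant Matchings and Allocations}\label{sec:matching}

An invariant matching or allocation defines a coupling $\Gamma$ of $\mu$ and
$\nu$, jointly stationary with them, for which $\tail_\Gamma(r)=P[X>r]$. We
prove both bounds for general couplings, and pass to matchings and allocations
at the end.

%-----------------------------------------
\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
If $\Gamma$ is a coupling of $\mu$ and $\nu$ and $(\mu,\nu,\Gamma)$ is
stationary, then
\[
 \liminf_{R\to\infty}\frac1{\log\log R}
 \int_\e^R\frac{\tail_\Gamma(r)}{\sqrt{\log r}}\,dr\ge\gamma.
\]
Consequently $\limsup_{r\to\infty}r\sqrt{\log r}\,\tail_\Gamma(r)\ge\gamma$.
\end{proposition}

\begin{proof}
Let $\varphi$ be given by Theorem~\ref{thm:test}, for $T\ge T_0$. By mass
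transport,
\begin{align*}
 \sigma\Bigl(\frac12-\eps\Bigr)nh\le E\int_Q\varphi\,d(\nu-\mu)
 &=E\int_{Q\times\R^2}\bigl(\varphi(y)-\varphi(x)\bigr)\,d\Gamma\\
 &\le\frac1{s_*}\int_0^{\e^T}
 \frac{\tail_\Gamma(r)\,dr}{\sqrt{\max\{\log r,\e^{-\ell}T\}}}.
\end{align*}
Integrate over $T\in[T_0,\log R]$ against $dT/T$. The range $r<\e$ contributes
a bounded amount, because $\tail_\Gamma\le1$. For $t=\log r\ge1$,
\[
 \int_t^\infty\frac{dT}{T\sqrt{\max\{t,\e^{-\ell}T\}}}=\frac{\ell+2}{\sqrt t}.
\]
The lower limit in the statement is therefore at least
$\gamma(1-2\eps)nh/(\ell+2)$. Let $n\to\infty$, then $h\to0$, then $\eps\to0$.
The last assertion follows from $\int_\e^Rdr/(r\log r)=\log\log R$.
\end{proof}

%-----------------------------------------
\subsection{From fluxes to jumps}

Let $\eta$ be the probability density proportional to $(1+|x|)^{-5}$, and set
\[
 \bar\mu:=\eta*\mu,\qquad\bar\nu:=\eta*\nu,\qquad
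 \beta:=\min\{\bar\mu,\bar\nu\}.
\]
If $D$ is the distance from the origin to $\cR$, then
$1/\bar\mu(0)\le C(1+D)^5$, and similarly for $\cB$. Hence
\begin{equation}\label{eq:negative}
 \|1/\beta\|_p<\infty\qquad\text{for all }p<\infty.
\end{equation}
A \emph{plan} is a nonnegative factor measure $K$ on $\R^2\times\R^2$ whose
marginals have densities $K^{(1)},K^{(2)}$. We write
$\partial K:=K^{(1)}-K^{(2)}$, and record the logarithmic jump lengths in the
measure
\[
 \Lambda_K(A):=E\,K(\{(x,y):x\in Q,\ \log|x-y|\in A\}),\qquad A\subset\R.
\]

\begin{lemma}\label{lem:jumps}
Let $\eps,r,\delta>0$, and let $V$ be a factor vector field with
$\|V\|_8+\|\nabla V\|_2<\infty$. There are a plan $K$, supported on
$\{|x-y|=r\}$, and a factor $H$ such that
$\nabla\cdot V=\partial K+\nabla\cdot H$ and, with $C=C(\eps)$,
\begin{gather*}
 E[K^{(1)}]\le(1+\eps)\frac{\|V\|_1}r,\qquad
 K^{(1)},K^{(2)}\le C\delta\beta,\\
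 \|H\|_2\le C\Bigl(r\|\nabla V\|_2+\frac{\|V\|_8^2}{\delta r}\Bigr).
\end{gather*}
\end{lemma}

\begin{proof}
Take sufficiently many equally spaced unit vectors $\omega_i$. Expressing a
vector in terms of the two adjacent directions gives
$v=\sum_ip_i(v)\omega_i$, where the $p_i$ are nonnegative and Lipschitz, and
$\sum_ip_i(v)\le(1+\eps)|v|$. Set
\[
 q_i(x):=\min\bigl\{p_i(V(x)),\ \delta r\beta(x),\
 \delta r\beta(x+r\omega_i)\bigr\}.
\]
Let $K$ send the mass $r^{-1}q_i(x)\,dx$ from $x$ to $x+r\omega_i$, for each
$i$. The bounds on its marginals are immediate. In the sense of distributions,
\[
 \partial K=\sum_i\frac{q_i-q_i(\cdot-r\omega_i)}r
 =\nabla\cdot\sum_i\omega_i\int_0^1q_i(\cdot-sr\omega_i)\,ds.
\]
We may thus take
$H=\sum_i\omega_i\int_0^1\bigl(p_i(V)-q_i(\cdot-sr\omega_i)\bigr)\,ds$. A
translation by at most $r$ changes $p_i(V)$ by at most $Cr\|\nabla V\|_2$ in
$\|\cdot\|_2$, and
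\[
 0\le p_i(V)-q_i\le\frac{p_i(V)^2}{\delta r}
 \Bigl(\frac1\beta+\frac1{\beta(\cdot+r\omega_i)}\Bigr).
\]
H\"older's inequality and \eqref{eq:negative} give the bound on $H$.
\end{proof}

\begin{proposition}\label{prop:block}
For every $\eps>0$ there are $\ell,T_0>0$ and, for $T\ge T_0$, plans $K_T$ and
factors $H_T$, measurable in $T$, such that
\begin{gather}
 \sigma(S_{\e^{-\ell}T}-S_T)\xi=\partial K_T+\nabla\cdot H_T,
 \label{eq:block-div}\\
 K_T^{(1)},K_T^{(2)}\lesssim\e^{-\sqrt T}\beta,\qquad
 \|H_T\|_2\lesssim\sqrt T\,\e^{-\sqrt T}.\label{eq:block-error}
\end{gather}
The measure $\Lambda_{K_T}$ is supported in $[\e^{-2\ell}T,T]$, and, as
measures on $(0,\infty)$,
\begin{equation}\label{eq:block-lengths}
 \frac1\ell\int_{T_0}^\infty\Lambda_{K_T}\,\frac{dT}T
 \le(\gamma+\eps)\,t^{-1/2}\e^{-t}\,dt.
\end{equation}
\end{proposition}

\begin{proof}
Use Theorem~\ref{thm:flux} with accuracy $\eps'$. Apply Lemma~\ref{lem:jumps},
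with the same accuracy, to each $\sigma V_j$, taking $r=r_{j+1}$ and
$\delta=\e^{-\sqrt T}$. Adding the plans and the errors gives
\eqref{eq:block-div}. Both $r_{j+1}/r_j$ and $1/r_{j+1}$ are exponentially
small in $T$, so \eqref{eq:block-error} follows from \eqref{eq:flux-bounds}.

The measure $\Lambda_{K_T}$ consists of atoms at the points
$t=t_{j+1}\in[\e^{-2\ell}T,T]$, of mass at most
$(1+\eps')(1-h)^{-1/2}\sigma v_j\sqrt t\,\e^{-t}$. For each $j$, the
substitution $t=t_{j+1}$ turns $dT/T$ into $dt/t$. Since $\ell\ge nh$ and
$h<\eps'$, we obtain \eqref{eq:block-lengths} with the constant
$(1+\eps')(1-\eps')^{-1/2}\sigma(s_*/2+\eps')$. This is at most $\gamma+\eps$
when $\eps'$ is small.
\end{proof}

%-----------------------------------------
\subsection{Superposition over all scales}

To reach $\gamma$ itself, the accuracy must improve with the scale. We choose
weights that cover every frequency exactly once and vary slowly enough to
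leave the tail unaffected.

\begin{proposition}\label{prop:superposition}
There are a plan $K$ and a factor $H$ with
\[
 \bar\mu-\bar\nu=\partial K+\nabla\cdot H,\qquad
 K^{(1)},K^{(2)}\le\beta/2,\qquad\|H\|_2<\infty,
\]
and $\tail_K(r)\le(\gamma+o(1))/(r\sqrt{\log r})$ as $r\to\infty$.
\end{proposition}

\begin{proof}
For $i\ge1$ apply Proposition~\ref{prop:block} with $\eps=1/i$. Write
$\tau=\log T$, and denote the resulting objects by $\ell_i$, $K_{i,\tau}$ and
$H_{i,\tau}$. By \eqref{eq:block-error}, there is $\tau_i\ge i$, beyond the
threshold of that proposition, such that the marginals of
$\ell_i^{-1}\int_{\tau_i}^\infty K_{i,\tau}\,d\tau$ are at most
$2^{-i-1}\beta$ and
$\ell_i^{-1}\int_{\tau_i}^\infty\|H_{i,\tau}\|_2\,d\tau\le2^{-i}$.

\textit{The weights.} Consider the commuting operators
\[
 A_0:=\mathrm{Id},\qquad
 A_iw(\tau):=\frac1{\ell_i}\int_0^{\ell_i}w(\tau+s)\,ds.
\]
Put $\ell_0=0$ and $d_i=\ell_i+\ell_{i+1}$. For $i\ge0$, let $\chi_i$ increase
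linearly from $0$ to $1$ on an interval of length $(i+1)d_i$, and be constant
on either side. Let $I_i$ be the $2d_i$-neighborhood of that interval. We place
the intervals so that $I_0,I_1,\dots$ are disjoint, in increasing order, and
$I_i\subset[\tau_{i+1},\infty)$. Then
\[
 w_i:=A_{i-1}\chi_{i-1}-A_{i+1}\chi_i\qquad(i\ge1)
\]
takes values in $[0,1]$ and has compact support in $[\tau_i,\infty)$. Define
\[
 K:=\sum_{i\ge1}\frac1{\ell_i}\int w_i(\tau)K_{i,\tau}\,d\tau,\qquad
 H':=\sum_{i\ge1}\frac1{\ell_i}\int w_i(\tau)H_{i,\tau}\,d\tau.
\]
By the choice of $\tau_i$, the marginals of $K$ are at most $\beta/2$, and
$\|H'\|_2\le1$.

\textit{The divergence.} Let $\Xi(\tau)=\sigma S_{\e^\tau}\xi$. By
\eqref{eq:block-div}, the $i$th term of $\partial K+\nabla\cdot H'$ is
\[
 \frac1{\ell_i}\int w_i(\tau)\bigl(\Xi(\tau-\ell_i)-\Xi(\tau)\bigr)\,d\tau
 =\int(A_iw_i)'(\tau)\,\Xi(\tau)\,d\tau.
\]
These terms telescope, since
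$\sum_{i=1}^mA_iw_i=A_1\chi_0-A_{m+1}A_m\chi_m$. The derivative of
$A_{m+1}A_m\chi_m$ is a probability density on $I_m$, and
$\|\Xi(\tau)\|_2\to0$ as $\tau\to\infty$. Therefore
\[
 \partial K+\nabla\cdot H'=\sigma\overline S\xi,\qquad
 \overline S:=\int(A_1\chi_0)'(\tau)\,S_{\e^\tau}\,d\tau.
\]
The multiplier $\overline S$ is bounded, compactly supported, and equal to $1$
near the origin. The Fourier transform $\widehat\eta$ is Lipschitz and square
integrable, with $\widehat\eta(0)=1$. Thus
$-i\sigma(\widehat\eta-\overline S)(k)\,k/|k|^2$ belongs to $L^2$. By the
isometry \eqref{eq:isometry}, applying it to $\xi$ gives a factor $H''$ with
$\|H''\|_2<\infty$ and
$\nabla\cdot H''=\bar\mu-\bar\nu-\sigma\overline S\xi$. Take $H=H'+H''$.

\textit{The tail.} Let $w_i^+(\tau)=\sup_{[\tau,\tau+2\ell_i]}w_i$. The
support property in Proposition~\ref{prop:block} and \eqref{eq:block-lengths}
give
\[
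 \Lambda_K\le\sum_{i\ge1}\Bigl(\gamma+\frac1i\Bigr)w_i^+(\log t)\,
 t^{-1/2}\e^{-t}\,dt.
\]
By monotonicity, $w_i^+(\tau)\le\chi_{i-1}(\tau+2d_{i-1})-\chi_i(\tau)$. Hence,
as $\tau\to\infty$,
\[
 \sum_{i\ge1}w_i^+(\tau)
 \le1+\sum_{i\ge1}\bigl(\chi_i(\tau+2d_i)-\chi_i(\tau)\bigr)
 \le1+\sum_{i\ge1}\frac2{i+1}\one_{I_i}(\tau)=1+o(1).
\]
Each $w_i^+$ has bounded support, so the terms $1/i$ also contribute $o(1)$.
Integrating over $t>\log r$ proves the tail bound.
\end{proof}

%-----------------------------------------
\subsection{Conclusion}

The error $H$ is removed by Moser's flow \cite{Moser}. Stationary versions of
the passage from a flux to a coupling appear in \cite{HLe,HM}; the form we need
is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:flow}
Let $\rho_0,\rho_1\ge\beta/2$ be factor densities of finite mean. If
$\rho_0-\rho_1=\nabla\cdot H$ for a factor $H$ with $\|H\|_2<\infty$, then they
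have a factor coupling whose tail is $O(r^{-3/2})$.
\end{lemma}

Take $K,H$ from Proposition~\ref{prop:superposition}, and apply the lemma to
$\rho_0=\bar\mu-K^{(1)}$ and $\rho_1=\bar\nu-K^{(2)}$. Adding $K$ to the
resulting coupling gives a coupling of $\bar\mu$ and $\bar\nu$. Convolution
with $\eta$ couples $\mu$ with $\bar\mu$, and $\nu$ with $\bar\nu$, with tails
$O(r^{-3})$. The composition of the three is a factor coupling $\Gamma$ of
$\mu$ and $\nu$, and
\begin{equation}\label{eq:coupling}
 \tail_\Gamma(r)\le\tail_K(r-2\sqrt r)+O(r^{-3/2})
 \le\frac{\gamma+o(1)}{r\sqrt{\log r}}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Here $\gamma=s_*/(2\sqrt\pi)$. By Proposition~\ref{prop:lower} and
\eqref{eq:coupling}, it suffices to find an invariant matching with the same
tail as $\Gamma$. We use averaging and compactness, as in \cite{HP,HPPS}.

The restriction of $\Gamma$ to pairs of points in $[0,N]^2$ is a finite doubly
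substochastic matrix. By the Birkhoff--von Neumann theorem it is the
conditional mean, given $(\mu,\nu)$, of a random partial matching, which we
view as a point measure on $\R^2\times\R^2$. Translate this matching and
$(\mu,\nu)$ by an independent uniform vector in $[-N,0]^2$, obtaining
$(\mu_N,\nu_N,\cM_N)$. The pair $(\mu_N,\nu_N)$ has the law of $(\mu,\nu)$ and
dominates the marginals of $\cM_N$. The triples are therefore tight in the
vague topology. Any subsequential limit $(\mu',\nu',\cM)$ is translation
invariant, and $\cM$ is a partial matching of the independent Poisson processes
$\mu',\nu'$.

For $f\in C_c(\R^2\times\R^2)$, the variables $\int f\,d\cM_N$ are bounded in
$L^2$, and by stationarity their means converge to $E\int f\,d\Gamma$. So $\cM$
and $\Gamma$ have the same intensity measure, and in particular the same tail.
Both marginals of $\cM$ then have intensity one, so that $\cM$ is perfect. An
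independent uniform element of $O(2)$ makes the law isometry invariant without
changing the tail.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allocation}]
Here $\gamma=s_*/(2\sqrt{2\pi})$, and the lower bounds again follow from
Proposition~\ref{prop:lower}. For each Voronoi cell $C$ of $\cR$, list the
points $z_1,z_2,\dots$ of $\cR$ by their distance from the nucleus of $C$. Cut
$C$ by vertical lines, from left to right, into pieces of areas
$\Gamma(\{z_m\}\times C)$, and allocate the $m$th piece to $z_m$. This is a
factor, and every point receives unit area. It differs from $\Gamma$ only by a
rearrangement within each cell. If $C_0$ is the cell containing the origin,
mass transport gives
\[
 P[X>r]\le\tail_\Gamma(r-\sqrt r)+P[\operatorname{diam}C_0>\sqrt r].
\]
The diameter of $C_0$ has moments of all orders, so \eqref{eq:coupling}
completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
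\appendix
\section{Proofs of Technical Results}\label{app}

\subsection{The Profile Equation}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
The substitution $W(s)=s\,g(s^2)$ turns \eqref{eq:ode} into
\[
 g(z)=\Bigl(\int_0^1\bigl(1-\theta z\,g(\theta z)\bigr)^2d\theta\Bigr)^{1/2}.
\]
On a small complex disc about $0$, the right-hand side is a contraction for
the supremum norm on the set of holomorphic $g$ that satisfy $|g-1|\le1/2$ and
are real on the real axis. This gives a local solution with $W'(0)=g(0)=1$,
for which $U(y)=\frac12\int_0^{|y|^2}g$ is smooth near $0$.

The equation is regular as long as $W>0$. While $sW<1$, the solution is
strictly increasing and bounded by $1/s$. It therefore continues until $sW$
reaches $1$, which happens at a finite $s_*$. If $W_1,W_2$ are two positive
solutions, then $(W_1^2-W_2^2)^2$ is nonincreasing as long as
$sW_1,sW_2\le1$. This proves uniqueness.

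At $|y|=s<s_*$ the eigenvalues of $D^2U$ are $W'(s)$ and $W(s)/s$. They are
positive, with product $(1-sW)^2$, which gives \eqref{eq:MA}. Finally, $W$
increases from $0$ to $1/s_*$, which gives the assertion about $\nabla U$.
\end{proof}

\subsection{Estimates on Frequency Bands}

\begin{proof}[Proof of Lemma~\ref{lem:bands}]
By the exponential formula for Poisson processes, the variables
$\int g\,d\xi$ are centered. For $m\ge2$, the joint cumulant of
$\int g_1\,d\xi,\dots,\int g_m\,d\xi$ is $c_m\int g_1\cdots g_m$, with constants
$c_m$ and $c_2=2\pi$. In particular
\begin{equation}\label{eq:isometry}
 \|g*\xi\|_2^2=2\pi\int g^2=\frac1{2\pi}\int|\widehat g(k)|^2\,dk,
\end{equation}
which defines $g*\xi$ for every real $g\in L^2$. If $\widehat g$ is supported
in $\{|k|\le\e^{-t}\}$, Cauchy--Schwarz gives
$\sup|g|\le\e^{-t}\|g\|_{L^2}$. For such kernels, the joint cumulant is thus
at most
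\begin{equation}\label{eq:cumulant}
 |c_m|\,\e^{-(m-2)t}\prod_{i=1}^m\|g_i\|_{L^2}
\end{equation}
in absolute value. For $t\ge0$ this implies $\|g*\xi\|_p\le C_p\|g*\xi\|_2$.

The multiplier $S_t-S_{t'}$ takes values in $[0,1]$, vanishes unless
$t\le\log(1/|k|)\le t'+1$, and equals $1$ when $t+1\le\log(1/|k|)\le t'$.
Evaluating \eqref{eq:isometry} in polar coordinates gives
\eqref{eq:general-bands}, hence \eqref{eq:bands} and the bounds on $J$. It
also gives
\begin{equation}\label{eq:band-cov}
 E\bigl[\nabla\psi_j[f]\otimes\nabla\psi_j[g]\bigr]
 =\frac{ht_{j-1}-\sqrt T+O(1)}{ht_{j-1}}
 \fint fg\;\omega\otimes\omega\,d\omega.
\end{equation}
Distinct bands have disjoint spectra and are uncorrelated. All joint cumulants
of order at least three tend to zero by \eqref{eq:cumulant}, so the method of
moments gives the Gaussian limit.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
The first estimate follows from
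$E[\Phi\nabla\psi_j[f]]=-E[\psi_j[f]\nabla\Phi]$ and \eqref{eq:bands}. For the
second, let $A$ and $B$ be components of $\nabla\psi_j[f]$ and
$\nabla\psi_j[g]$, and put $\Theta=AB-E[AB]$. By \eqref{eq:band-cov}, we must
show that $E[\Phi\Theta]\to0$.

Let $R=\sqrt\delta\,r_{j-1}$ and $\overline\Theta=\fint_{B_R}\Theta$. The
oscillation of $\Phi$ on $B_R$ is $\lesssim\sqrt\delta$, so by stationarity
\[
 |E[\Phi\Theta]|=\Bigl|E\fint_{B_R}\Phi\Theta\Bigr|
 \lesssim\sqrt\delta+E\bigl[\overline\Theta^2\bigr]^{1/2}.
\]
Write $c_{AB}(x)=E[A(0)B(x)]$, and similarly for the other pairs. Then
$E[\Theta(0)\Theta(x)]$ equals $c_{AA}c_{BB}+c_{AB}c_{BA}$ plus a fourth
cumulant, which is $\lesssim r_j^{-2}$ by \eqref{eq:cumulant}. By Plancherel's
theorem, each of the four covariance functions satisfies
\[
 \int c^2\lesssim\int_{|k|\ge1/(\e\delta r_{j-1})}|k|^{-4}\,dk
 \lesssim(\delta r_{j-1})^2.
\]
Hence
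$E[\overline\Theta^2]\lesssim(\delta r_{j-1}/R)^2+r_j^{-2}
=\delta+r_j^{-2}\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trunc}]
Write $\psi=\psi_j[f]$ and $L=M\delta r_{j-1}$. Let $\psi^\flat$ be $\psi$
with its values projected onto $[-L,L]$, and set
\[
 \psi^\sharp(x):=\inf_{y\in\R^2}\bigl(\psi^\flat(y)+M|x-y|\bigr).
\]
This factor is $M$-Lipschitz and bounded by $L$. It agrees with $\psi$ at the
origin if $|\psi(0)|\le L$ and $|\psi(y)-\psi(0)|\le M|y|$ for all $y$.
Morrey's inequality gives
\[
 \sup_{y\ne0}\frac{|\psi(y)-\psi(0)|}{|y|}
 \le C\sup_{R>0}\Bigl(\fint_{B_R}|\nabla\psi|^{12}\Bigr)^{1/12}.
\]
Wiener's maximal inequality \cite{Wiener} states that
$P[\sup_R\fint_{B_R}F>\lambda]\le CE[F]/\lambda$ for every stationary
$F\ge0$. Together with \eqref{eq:bands} and Markov's inequality, it yields
$P[\psi^\sharp(0)\ne\psi(0)]\le CM^{-12}$. The two gradients agree almost
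everywhere on $\{\psi^\sharp=\psi\}$. Therefore
\[
 \|\nabla\psi^\sharp-\nabla\psi\|_2
 \le M(CM^{-12})^{1/2}+\|\nabla\psi\|_4(CM^{-12})^{1/4}\le CM^{-3}.
\]
Let $\widetilde\psi_j[f]$ be a standard mollification of $\psi^\sharp$ at
scale $r_j/M^3$. It satisfies the three pointwise bounds. Mollification
contracts $\|\cdot\|_2$, and changes $\nabla\psi$ by at most
$r_jM^{-3}\|\nabla^2\psi\|_2\le CM^{-3}$. This proves the last bound.
\end{proof}

\subsection{Transport Along a Stationary Flow}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Convolve $\rho_0,\rho_1,H$ with a smooth, compactly supported probability
density. This moves mass by a bounded distance, so it suffices to couple the
convolved densities. We may thus assume that all three fields are smooth, that
$\rho_0,\rho_1>0$, and, by \eqref{eq:negative} and Jensen's inequality, that
$1/\rho_0$ and $1/\rho_1$ have moments of all orders. The identity
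$\rho_0-\rho_1=\nabla\cdot H$ implies $E[\rho_0]=E[\rho_1]$.

For $s\in[0,1]$ set $\rho_s=(1-s)\rho_0+s\rho_1$ and $v_s=H/\rho_s$, so that
$\partial_s\rho_s+\nabla\cdot(\rho_sv_s)=0$. Let $\Psi_s$ be the flow of $v$,
defined on the open set $D_s$ of points whose trajectory exists up to time
$s$. By Liouville's formula, $\Psi_s$ pushes $\rho_0\one_{D_s}$ forward to
$\rho_s\one_{\Psi_s(D_s)}$. Mass transport and H\"older's inequality give
\[
 E\Bigl[\rho_0(0)\int_0^1\one_{0\in D_s}\,|\partial_s\Psi_s(0)|^{3/2}\,ds\Bigr]
 \le\int_0^1E\bigl[|H|^{3/2}\rho_s^{-1/2}\bigr]\,ds<\infty.
\]
The trajectory from the origin thus has finite length almost surely, and
cannot escape to infinity. By stationarity, the complement of $D_1$ is almost
surely a null set. The image of $\rho_0$ under $\Psi_1$ is at most $\rho_1$
and has the same intensity, so it equals $\rho_1$. Finally, the last display
gives $E[\rho_0(0)|\Psi_1(0)|^{3/2}]<\infty$, and Markov's inequality gives
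the tail bound.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
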